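\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\divf}{{\rm div}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\cyc}{{\rm cyc}}
\newcommand{\nis}{{\rm nis}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Bloch's formula with modulus]
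{A direct proof of Bloch's formula for 0-cycles with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}\emph{Abstract.}
Gupta and Krishna used class field theory to identify the Chow group of
0-cycles with modulus with the Kato-Saito idele class group, for a smooth
projective variety over a finite field. We give a short direct proof, valid for
every regular quasi-projective variety over every field. It needs only the
Gersten resolution for Milnor $K$-theory and elementary approximation of
symbols.
\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
\subsection{Motivation}
By theorems of Bloch \cite{Bloch}, Quillen \cite{Quillen} and Kato \cite{Kato},
the Chow group of 0-cycles on a smooth variety $X$ of dimension $d$ is the top
cohomology of its $d$-th $K$-sheaf. Given an effective Cartier divisor
$D \subset X$, each side of this formula has a relative version. These are the
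Chow group with modulus $\CH_0(X|D)$ of Kerz and Saito \cite{Kerz-Saito} and
the idele class group $C_{KS}(X,D)$ of Kato and Saito \cite{Kato-Saito}.
Bloch's formula with modulus is the assertion that they agree.

Binda, Krishna and Saito \cite{BKS} proved this formula for smooth
quasi-projective surfaces. Gupta and Krishna \cite{GK-K} proved it over an
algebraically closed field when $X$ is affine, or when $X$ is projective and
$D$ is integral. In \cite[Theorem~1.1]{GK}, they proved it for all smooth
projective $X$ and all $D$ over a finite field or its algebraic closure.

The last proof is indirect. It embeds each group in a quotient of
$\pi_1^{\rm ab}(X \setminus D)$ and then shows that the two quotients coincide.
This takes the class field theories of \cite{Kato-Saito} and \cite{Kerz-Saito},
the case of surfaces, a finiteness theorem for $C_{KS}(X,D)$, the ramification
theory of Kato and Matsuda, and a moving lemma based on Bertini theorems.

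Later, R\"ulling and Saito \cite{RS-cycle} constructed the map
$\CH_0(X|D) \to C_{KS}(X,D)$ over any field when $D_{\rm red}$ has simple normal
crossings, by way of a projective bundle formula. For projective $X$ over a
perfect field, they also paired $C_{KS}(X,D)$ with sections of reciprocity
sheaves \cite{RS-purity}. This suggests a second approach to injectivity, which
would rest on the cohomological theory of those sheaves.

In this paper we compare the two groups directly, using none of these results.

\subsection{Bloch's formula over an arbitrary field}\label{sec:Results}
Let $k$ be a field and let $X$ be a regular quasi-projective $k$-scheme of pure
dimension $d \ge 1$. Let $\iota \colon D \hookrightarrow X$ be an effective
Cartier divisor with complement $U$. The group $\CH_0(X|D)$ is the quotient of
the group of 0-cycles $\sZ_0(U)$ by the cycles $\nu_*\divf(f)$. Here
$\nu \colon \wt{W} \to X$ is the normalization of an integral closed curve
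$W \not\subset D$, and $f \in k(W)^\times$ is congruent to $1$ modulo
$\nu^*(D)$. The idele class group is
\[
C_{KS}(X,D) = H^d_\nis(X, \sK^M_{d,(X,D)}), \qquad
\sK^M_{d,(X,D)} = \Ker(\sK^M_{d,X} \to \iota_*\sK^M_{d,D}).
\]
For a closed point $x \in U$, the Gersten complex identifies
$H^d_x(X, \sK^M_{d,(X,D)})$ with $\Z$. Forgetting supports gives the cycle class
map $\sZ_0(U) \to C_{KS}(X,D)$.

\begin{thm}\label{thm:Main}
For all $k$, $X$ and $D$ as above, the cycle class map descends to an
isomorphism
\[
\cyc_{X|D} \colon \CH_0(X|D) \xrightarrow{\cong} C_{KS}(X,D).
\]
\end{thm}

This contains \cite[Theorem~1.1]{GK}. To our knowledge, it is new in this
generality when $d \ge 3$. We do not reprove the results of \cite{GK} on
fundamental groups or on normal varieties.

\subsection{Application to push-forward maps}
The following consequence was conjectured in \cite[Conjecture~1.7]{GK} for
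smooth projective varieties over a perfect field.

\begin{cor}\label{cor:PF}
Let $(X',D')$ and $(X,D)$ be two pairs as in Theorem~\ref{thm:Main}, and let
$f \colon X' \to X$ be a proper $k$-morphism with $f^*(D) \subset D'$. The
push-forward of 0-cycles induces a homomorphism
$f_* \colon C_{KS}(X',D') \to C_{KS}(X,D)$. It is bijective if $D' = f^*(D)$ and
$f$ is an isomorphism over $U$.
\end{cor}

\subsection{An overview of the proof}
The group $C_{KS}(X,D)$ is computed by a Cousin complex. This consists of the
Gersten complex of $U$ together with local cohomology groups at the points of
$D$. We show by induction on codimension that each of these local groups has a
presentation of the same shape as that of $\CH_0(X|D)$, with symbols
$\{f, u_2, \ldots, u_r\}$ in place of functions $f$. The last step of the
induction is Theorem~\ref{thm:Main}.

Each step needs two facts. The first is that a symbol satisfying the modulus
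condition has no boundary along $D$ (Proposition~\ref{prop:Vanish}). To see this,
we write $f = 1 + sa$ with $s$ an equation of $D$, replace $s$ by a variable $z$,
and compare $z = 0$ with $z = s$.

The second is that a relation which holds on the Henselization at one point of
$D$ can be realized globally, without disturbing the other points of $D$ of the
same dimension (Proposition~\ref{prop:Key}). This concerns a symbol
$\{f, g, \ldots\}$ near a point of codimension two. We use the Chinese remainder
theorem twice, first to modify $f$, and then to make $g$ close to $1$ at the
finitely many points where the symbol is still bad.

Several ingredients come from earlier work. Induction over Henselizations
through the coniveau spectral sequence is the method of Kato and Saito, who
proved the surjectivity in Theorem~\ref{thm:Main}
\cite[Theorem~2.5]{Kato-Saito}; see also Kerz \cite{Kerz11}. The lemmas of
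\S~\ref{sec:Local} are of a familiar kind, and we prove them for completeness.
For the identity in Lemma~\ref{lem:Deep}, compare \cite[Lemma~2.7]{RS18}; for
Lemma~\ref{lem:Norm}, compare \cite[Proposition~4.2]{Kato-Saito}. Trading a
function on one curve for functions on others, which is the effect of
Proposition~\ref{prop:Key}, also underlies the moving lemmas of \cite{Levine},
\cite{BK} and \cite{GK}. The quadratic equation in Lemma~\ref{lem:Separate}
adapts a device of Artin \cite{Artin}.

We set up the modulus condition in \S~\ref{sec:Gersten}, prove the second fact in
\S~\ref{sec:Approx}, and prove the first fact and the main results in
\S~\ref{sec:BF}.

\subsection{Notation}
All rings and schemes are over $k$. Sheaves and cohomology refer to the
Nisnevich topology, and $K_r$ means Milnor $K$-theory. For a point $x$ of a
scheme $T$, we let $\fm_x$ be the maximal ideal of $\sO_{T,x}$ and put
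$T_x = \Spec \sO^h_{T,x}$. The normalization of an integral scheme $W$ is
$\wt{W}$. The pair $(X,D)$ of \S~\ref{sec:Results} is fixed. On any $X$-scheme, we
write $D$ for the inverse image of $D$ and $I$ for its ideal.

\section{Relative Milnor $K$-groups in dimension one}\label{sec:Local}
In this section we list the results that we quote, and then prove three lemmas
about symbols.

\subsection{Recollections}
Besides standard commutative algebra, we use the following.

\begin{enumerate}
\item[(K1)]
The Milnor $K$-groups of the residue fields of an excellent scheme, with the
residue maps computed on normalizations, form the Gersten complex. Norms make
this complex covariant for finite morphisms. It is contravariant for smooth
morphisms, localizations and Henselizations, and these pull-backs commute with
finite push-forward in Cartesian squares. See \cite[\S~1]{Kato} and
\cite[\S\S~1--4]{Rost}.
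\item[(K2)]
(Kerz \cite{Kerz09}, \cite[Proposition~10, Theorem~13]{Kerz10}.)
For local rings $A$, there is a natural surjection of graded rings
$K_*(A) \to \wh{K}_*(A)$ onto improved Milnor $K$-theory. It is bijective in
degrees $\le 1$. It is bijective in all degrees if $A$ is a field or has infinite
residue field. If $A$ is regular and contains a field, the Gersten complex of
$\Spec A$ in weight $n$ is a resolution of $\wh{K}_n(A)$.
\item[(K3)]
The Nisnevich cohomology of a Noetherian scheme vanishes above its dimension
\cite[\S~1.2]{Kato-Saito}. That of a Henselian local scheme vanishes in positive
degrees.
\end{enumerate}

Let $Y$ be a regular excellent scheme. By (K2), the Gersten complex resolves the
sheaf $\wh{\sK}_{n,Y}$ by sums of direct images from points, so it computes
cohomology with supports. For an integral closed subscheme $W \subset Y$ of
codimension $i$, we get
\begin{equation}\label{eqn:Purity}
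H^i_W(Y, \wh{\sK}_{i+r}) =
\Ker\Big(K_r(k(W)) \to \bigoplus_{x \in W^{(1)}} K_{r-1}(k(x))\Big).
\end{equation}
This is compatible with the pull-backs in (K1) and with multiplication by
symbols of units on $Y$.

\subsection{Approximation}\label{sec:Weak}
Let $B$ be a semilocal Dedekind domain with fraction field $K$ and Jacobson
radical $\fr$. Let $0 \ne I \subset \fr$ be an ideal and let $r \ge 1$.
\emph{If $r \ge 2$, we assume that the residue fields of $B$ are infinite.}
Let $K_r(B,I) \subset K_r(K)$ be the subgroup generated by the symbols
\[
\{f, u_2, \ldots, u_r\}, \qquad f \in 1 + I, \quad u_j \in B^\times .
\]
If $B$ is local, units and Steinberg relations lift from $B/I$ to $B$. Hence (K2)
gives in this case
\begin{equation}\label{eqn:Kernel}
K_r(B,I) = \Ker\big(\wh{K}_r(B) \to \wh{K}_r(B/I)\big).
\end{equation}

\begin{lem}\label{lem:Deep}
If $h \in 1 + I\fr$, then $\{h\} \cdot K_{r-1}(K) \subset K_r(B,I)$.
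\end{lem}
\begin{proof}
We may assume $r \ge 2$. Choose generators $\pi_1, \ldots, \pi_n$ of the maximal
ideals such that $1 - \pi_i \in B^\times$. Since $\{\pi_i,\pi_i\} = \{\pi_i,-1\}$,
the group $K_{r-1}(K)$ is generated by symbols whose entries are units and
pairwise distinct $\pi_i$. We remove the $\pi_i$ one at a time.

Let $\pi$ be one of them and write $h = 1 + \pi c$ with $c \in I$. Put
$u = (1-\pi)/h \in B^\times$ and $h' = h/(1+c) \in 1 + cB$. Then $1 - u = \pi/h'$,
so that
\[
\{h, \pi\} = \{\pi, u\} = \{h', u\}.
\]
Thus removing $\pi$ from the symbol costs one factor $\pi$ in $h - 1$. As
$h - 1 \in I\pi_1 \cdots \pi_n$ at the start, the first entry stays in $1 + I$.
\end{proof}

For a maximal ideal $v$ of $B$, let $B_v$ be the Henselization of $B$ at $v$ and
let $K_v$ be its fraction field.

\begin{lem}\label{lem:Weak}
The map $K_r(K)/K_r(B,I) \to \bigoplus_v K_r(K_v)/K_r(B_v, IB_v)$ is bijective.
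\end{lem}
\begin{proof}
Put $J = I\fr$, $\Gamma = K^\times/(1+J)$ and $\Gamma_v = K_v^\times/(1 + JB_v)$.
Weak approximation gives $\Gamma = \bigoplus_v \Gamma_v$. Let $\ov{K}_*(K)$ be
the quotient of the ring $K_*(K)$ by the ideal generated by $1 + J$, and define
$\ov{K}_*(K_v)$ in the same way. Then $\ov{K}_*(K)$ is the tensor algebra of
$\Gamma$ modulo the elements $[t] \otimes [1-t]$ with $t \in K \setminus \{0,1\}$.
By weak approximation, these are exactly the elements
\begin{equation}\label{eqn:Steinberg}
\Big(\sum_v [t_v]\Big) \otimes \Big(\sum_v [1 - t_v]\Big), \qquad
t_v \in K_v \setminus \{0,1\}.
\end{equation}

Fix $v$. If $t_v \in JB_v$ and $1 - t_{v'} \in JB_{v'}$ for all $v' \ne v$, then
\eqref{eqn:Steinberg} equals $[t_v] \otimes \sum_{v' \ne v} [1 - t_{v'}]$. Every
element of $K_v^\times$ is a quotient of two elements of $JB_v$, and likewise at
each $v'$. So these relations kill $\Gamma_v \otimes \Gamma_{v'}$ for all
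$v' \ne v$. Modulo such mixed terms, \eqref{eqn:Steinberg} equals
$\sum_v [t_v] \otimes [1-t_v]$, and taking $t_{v'} \in JB_{v'}$ for $v' \ne v$
isolates the summand at $v$. Hence
$\ov{K}_r(K) = \bigoplus_v \ov{K}_r(K_v)$.

The images of $B^\times$ and $1 + I$ in $\Gamma$ are the direct sums of the images
of the groups $B_v^\times$ and $1 + IB_v$, respectively. So the image of
$K_r(B,I)$ in $\ov{K}_r(K)$ is the direct sum of the images of the groups
$K_r(B_v, IB_v)$. We conclude by Lemma~\ref{lem:Deep}.
\end{proof}

\subsection{Norms}
We keep the assumptions of \S~\ref{sec:Weak}.

\begin{lem}\label{lem:Norm}
Let $B \subset B'$ be a finite extension of excellent discrete valuation rings
with fraction fields $K \subset L$. Then $N_{L/K}(K_r(B', IB')) \subset K_r(B,I)$.
\end{lem}
\begin{proof}
Write $I = (s)$ and take a generator $\{1 + sa, u_2, \ldots, u_r\}$ of
$K_r(B', IB')$, with $a \in B'$. Let $A = B[z]_{(\fr, z)}$. Its normalization in
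$L(z)$ is the local ring $A \otimes_B B'$, in which $1 + za$ and the $u_j$ are
units. By (K1), the element
\[
\xi = N_{L(z)/K(z)}\{1 + za, u_2, \ldots, u_r\}
\]
has no residues on $\Spec A$. So $\xi \in \wh{K}_r(A)$ by (K2).

For $c \in \fr$, let $\xi(c) \in \wh{K}_r(B) \subset K_r(K)$ be the image of $\xi$
under $z \mapsto c$. Up to a fixed sign, this is the residue of
$\{z - c\} \cdot \xi$ at $z = c$. The projection formula and (K1) therefore give
$\xi(c) = N_{L/K}\{1 + ca, u_2, \ldots, u_r\}$. In particular, $\xi(0) = 0$. Since
$\xi(s)$ and $\xi(0)$ have the same image in $\wh{K}_r(B/I)$, we get
$\xi(s) \in K_r(B,I)$ from \eqref{eqn:Kernel}.
\end{proof}

\section{The modulus condition in the Gersten complex}\label{sec:Gersten}
We now extend the modulus condition from functions on curves to all terms of the
Gersten complex of $U$, and show that it is local along $D$.

\subsection{Admissible schemes}
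We call an $X$-scheme \emph{admissible} if it is obtained from $X$ in finitely
many steps, each of which replaces a scheme $T$ by a finite $T$-scheme or by some
$T_x$. If only steps of the second kind occur, we call it an \emph{iterated
Henselization} of $X$. This includes $X$ itself. Iterated Henselizations are
regular.

An admissible scheme $T$ is excellent, and each finite subset of $T$ lies in an
affine open subset. Let $T_{(r)}$ be the set of points whose residue field has
transcendence degree $r$ over $k$. This degree is a dimension function on $T$,
that is, it drops by one under immediate specialization. Indeed, this holds on
$X$, and among excellent schemes it is preserved by both kinds of steps. We put
\[
G_r(T) = \bigoplus_{w \in T_{(r)} \setminus D} K_r(k(w)),
\]
and let $\partial \colon G_r(T) \to G_{r-1}(T)$ be the differential of the Gersten
complex of $T \setminus D$.

\subsection{The subgroups $M_r$}
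Let $r \ge 1$ and $w \in T_{(r)} \setminus D$, and let $W$ be the closure of $w$.
If $W$ meets $D$, let $B(w)$ be the semilocal ring of $\wt{W}$ at the generic
points of $D \subset \wt{W}$. Its residue fields have transcendence degree $r-1$,
so \S~\ref{sec:Weak} applies, and we put $M(w) = K_r(B(w), I)$. If $W$ does not
meet $D$, we put $M(w) = K_r(k(w))$. Let
\[
M_r(T) = \bigoplus_{w \in T_{(r)} \setminus D} M(w) \subset G_r(T).
\]
By definition,
\begin{equation}\label{eqn:Chow}
\CH_0(X|D) = G_0(X)/\partial M_1(X).
\end{equation}
For $x \in T_{(r-1)} \cap D$, we put $Q_x = G_r(T_x)/M_r(T_x)$. We write
$\alpha_x \in Q_x$ for the image of an element $\alpha$ of $G_r(T)$ or $G_r(T_x)$.

\begin{lem}\label{lem:Local}
Let $T$ be admissible and let $r \ge 1$.
\begin{enumerate}
\item
The map $\alpha \mapsto (\alpha_x)_x$ induces an isomorphism
\[
G_r(T)/M_r(T) \xrightarrow{\cong} \bigoplus_{x \in T_{(r-1)} \cap D} Q_x .
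\]
\item
A finite morphism $\pi \colon T' \to T$ induces maps
$\pi_* \colon Q_{x'} \to Q_{\pi(x')}$, and
$(\pi_*\alpha)_x = \sum_{\pi(x') = x} \pi_*(\alpha_{x'})$ for $\alpha \in G_r(T')$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $w$ and $W$ be as above. The normalization of $W \times_T T_x$ is the disjoint
union of the Henselizations of $\wt{W}$ at the points over $x$. So the points $w'$
of $T_x$ over $w$ correspond to the maximal ideals $v$ of $B(w)$ over $x$, and
$B(w') = B(w)_v$. Hence (1) is the direct sum over $w$ of the isomorphisms of
Lemma~\ref{lem:Weak}.

For (2), we have $T' \times_T T_x = \coprod_{\pi(x') = x} T'_{x'}$. By
Lemma~\ref{lem:Norm}, push-forward sends $M_r(T'_{x'})$ into $M_r(T_x)$. The
formula is the base change property in (K1).
\end{proof}

\section{Approximation in codimension two}\label{sec:Approx}
The aim of this section is the following result, which is the main step of the
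proof.

\begin{prop}\label{prop:Key}
Let $T$ be admissible, let $r \ge 1$ and let $y \in T_{(r-1)} \cap D$. For every
$\gamma \in M_{r+1}(T_y)$, there exists $\gamma' \in G_{r+1}(T)$ such that
$(\partial\gamma')_y = (\partial\gamma)_y$, and $(\partial\gamma')_x = 0$ for all
other $x \in T_{(r-1)} \cap D$.
\end{prop}

\subsection{Three preliminary lemmas}\label{sec:Prelim}
In this subsection, $T$ is a normal integral admissible scheme whose generic
point is not in $D$, and $y \in D$ is a point of codimension two in $T$. Let
$R = \sO^h_{T,y}$, with maximal ideal $\fm$ and fraction field $F$. Let $B$ be the
semilocal ring of $\Spec R$ at the generic points of $D$. We call two elements of
$F^\times$ \emph{coprime} if their divisors on $\Spec R$ have no common component.

\begin{lem}\label{lem:Coprime}
The group $K_2(B,I)$ is generated by the symbols $\{f,g\}$ in which $f \in 1 + IB$
and $g \in B^\times$ are coprime.
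\end{lem}
\begin{proof}
Let $H$ be the subgroup generated by these symbols. Take any $f \in 1 + IB$ and
$g \in B^\times$, and write $IR = (s)$. Let $\fp_1, \ldots, \fp_n$ be the components
of $\divf(g)$; none of them lies in $D$. By the approximation theorem for Krull
domains, there is $a_i \in F$ which has a simple pole at $\fp_i$, has no other
pole, and vanishes at $\fp_j$ for $j \ne i$. Put $f_i = 1 + sa_i \in 1 + IB$. Then
$f \prod_i f_i^{\ord_{\fp_i}(f)}$ is coprime to $g$. So it suffices to treat the
case $f = f_i$.

By prime avoidance, choose $\lambda \in \fm \cap B^\times$ with
$\lambda \notin \fp_i$. Put $h = 1 - \lambda f$. Then $h/(1-\lambda) \in 1 + IB$, and
in particular $h \in B^\times$. Moreover, $h$ has a simple pole at $\fp_i$ and is a
unit along the zeros of $f$ and of $\lambda$. So $f$ is coprime to $gh^m$, where
$m = \ord_{\fp_i}(g)$, and $h/(1-\lambda)$ is coprime to $\lambda$. The relations
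$\{\lambda f, h\} = 0 = \{\lambda, 1 - \lambda\}$ give
$\{f,h\} = \{h/(1-\lambda), \lambda\} \in H$. Hence
$\{f,g\} = \{f, gh^m\} - m\{f,h\} \in H$.
\end{proof}

Let $T'$ be the normalization of $T$ in a finite extension of $k(T)$ inside $F$.
Since $R$ is normal, $T_y \to T$ factors through $T'$. Let $y' \in T'$ be the image
of the closed point. Then $T'_{y'} \to T_y$ is a finite morphism of integral
schemes of the same dimension which has a section, so it is an isomorphism. We
call $(T',y')$ a \emph{refinement} of $(T,y)$. Since $F$ is algebraic over $k(T)$,
any finite subset of $F$ lies in the function field of some refinement.

For $h \in k(T)^\times$, let $Z(h) \subset T$ be the union of the components of
$\divf(h)$ which pass through $y$.

\begin{lem}\label{lem:Separate}
Let $f, g \in k(T)^\times$ be coprime. After replacing $(T,y)$ by a refinement,
$Z(f) \cap Z(g)$ contains no point of codimension two in $T$ other than $y$.
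\end{lem}
\begin{proof}
We may assume that $Z(f)$ and $Z(g)$ are nonempty. They have no common
component, so their intersection contains only finitely many points of
codimension two. Let $A$ be the semilocal ring of $T$ at these points, and let
$\fa, \fb \subset A$ be the ideals of $Z(f)$ and $Z(g)$. The ring $A/(\fa + \fb)$ is
Artinian. Let $e \in A$ lift the idempotent which is $0$ at $y$ and $1$ at the other
points. Write $e^2 - e = a + b$ with $a \in \fa$ and $b \in \fb$. By Hensel's lemma,
there is $t \in \fm$ with $t^2 - t = a$. Then
\begin{equation}\label{eqn:Artin}
t(t-1) = a, \qquad (t-e)(t+e-1) = -b.
\end{equation}

Let $(T',y')$ be the refinement with function field $k(T)(t)$, and let $Z'(f)$ and
$Z'(g)$ be the corresponding subsets of $T'$. They map into $Z(f)$ and $Z(g)$. The
function $t$ is regular over $\Spec A$, and $t - 1$ and $t + e - 1$ are units at
$y'$. All components of $Z'(f)$ and $Z'(g)$ pass through $y'$. So \eqref{eqn:Artin}
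shows that, over $\Spec A$, the function $t$ vanishes on $Z'(f)$ and $t - e$
vanishes on $Z'(g)$.

Let $x' \in Z'(f) \cap Z'(g)$ have codimension two. It lies over a closed point of
$\Spec A$, and $t(x') = e(x') = 0$. Hence it lies over $y$. The ring $\sO_{T,y}[t]$
is \'etale over $\sO_{T,y}$, so it is normal and is the semilocal ring of $T'$ over
$y$. Its only maximal ideal containing $t$ is $(\fm_y, t)$. Thus $x' = y'$.
\end{proof}

\begin{lem}\label{lem:Cutoff}
Let $P \subset T$ be a finite set of points of codimension one or two whose closure
$\ov{P}$ does not contain $y$. Let $a, b \in k(T)$. Assume that no prime divisor
along which $a$ or $b$ has a pole contains both $y$ and a point of $P$. Then for
every $n \ge 1$, there is $e \in k(T)$ such that
\[
ea \in \fm_x^n \ \text{ for all } x \in P, \qquad (1-e)b \in \fm_y^n .
\]
\end{lem}
\begin{proof}
Let $A$ be the semilocal ring of $T$ at $P \cup \{y\}$. Consider its ideals
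\[
\fa = \{c \in A : ca \in \fm_x^n \text{ for all } x \in P\}, \qquad
\fb = \{c \in A : cb \in \fm_y^n\}.
\]
Since $T$ is normal, the zero set of $\fa$ lies in the union of $\ov{P}$ and the
polar prime divisors of $a$ which meet $P$. So it does not contain $y$. Likewise,
the zero set of $\fb$ lies in the union of $\ov{\{y\}}$ and the polar prime
divisors of $b$ through $y$. So it does not meet $P$. Hence $\fa + \fb = A$, and we
take $e \in \fa$ with $1 - e \in \fb$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Key}}
\emph{Step 1: reductions.}
The assertion is additive in $\gamma$, so we may assume that $\gamma \in M(w)$ for a
single point $w$ of $T_y$. Let $T'$ be the normalization of the closure of the
image of $w$ in $T$. The normalization of $\ov{\{w\}} \subset T_y$ is $T'_{y'}$ for a
point $y'$ over $y$. By Lemma~\ref{lem:Local}(2) and (K1), the push-forward of a
solution on $(T',y')$ is a solution on $(T,y)$. We may therefore assume that we are
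in the situation of \S~\ref{sec:Prelim}, with $\gamma \in K_{r+1}(B,I)$. For the same
reason, we may pass to refinements.

By Lemmas~\ref{lem:Coprime} and \ref{lem:Separate}, we may now assume that
\[
\gamma = \{f,g\} \cdot \theta, \qquad \theta = \{u_1, \ldots, u_{r-1}\},
\]
where $f \in 1 + IB$ and $g, u_j \in B^\times$ all lie in $k(T)$, and $Z(f) \cap Z(g)$
contains no point of codimension two other than $y$. Put
$\Sigma = (T_{(r-1)} \cap D) \setminus \{y\}$.

\emph{Step 2: modifying $f$.}
Let $P_1$ consist of the points of $\Sigma \cap Z(g)$ and the generic points of those
components of $D$ which do not contain $y$. Neither $Z(f)$ nor $Z(g)$ has a
component in $D$. So $P_1$ is finite, and by Step~1 it does not meet $Z(f)$.

Let $s$ generate $I$ in the semilocal ring of $T$ at $P_1 \cup \{y\}$. Put
$a = (f-1)/s$ and $b = a/f$. These lie in $B$, so each of their polar prime divisors
through $y$ is contained in $Z(f)$. Take $e$ from Lemma~\ref{lem:Cutoff}, with
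$P = P_1$ and $n = 1$, and put $f' = 1 + sea$. Since $f'/f = 1 - s(1-e)b$, we have
\begin{equation}\label{eqn:f}
f'/f \in 1 + I\fm_y, \qquad f' \in 1 + I\fm_x \ \text{ for } x \in P_1 .
\end{equation}

Call a point $x \in \Sigma$ \emph{good} if at least one of the following holds:
\begin{enumerate}
\item[(i)] $f' \in 1 + I\fm_x$;
\item[(ii)] $f' \in 1 + I\sO_{T,x}$ and $u_1, \ldots, u_{r-1} \in \sO_{T,x}^\times$.
\end{enumerate}
On a component of $D$ through $y$, condition (ii) holds at the generic point, and
hence on a dense open subset. On any other component, the same is true of (i) by
\eqref{eqn:f}. So the set $P_2 \subset \Sigma$ of points which are not good is finite.
By \eqref{eqn:f}, it does not meet $Z(g)$.

\emph{Step 3: modifying $g$.}
There are finitely many prime divisors $W \not\subset D$ along which
$\{f'\} \cdot \theta$ has a nonzero residue. Choose $n \ge 1$ such that
\begin{equation}\label{eqn:n}
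\fm_x^n \sO_{W,x} \subset I\fm_x \sO_{W,x}
\end{equation}
for all these $W$ and all $x \in W \cap (P_2 \cup \{y\})$. This is possible because
$\sO_{W,x}$ is a one-dimensional local domain in which $I$ is nonzero. Apply
Lemma~\ref{lem:Cutoff} again, now with $P = P_2$, $a = g - 1$ and $b = a/g$. Put
$g' = 1 + ea$. Since $g'/g = 1 - (1-e)b$, we have
\begin{equation}\label{eqn:g}
g'/g \in 1 + \fm_y^n, \qquad g' \in 1 + \fm_x^n \ \text{ for } x \in P_2 .
\end{equation}

\emph{Step 4: the element $\gamma' = \{f',g'\} \cdot \theta$ is a solution.}
Let $x \in \Sigma \cup \{y\}$, $h \in \sO_{T,x}^\times$ and $\xi \in K_r(k(T))$. For a
prime divisor $W$ through $x$, we have
$\partial_W(\{h\} \cdot \xi) = \pm\{h|_W\} \cdot \partial_W\xi$. So
Lemma~\ref{lem:Deep} gives the following.
\begin{enumerate}
\item[($*$)]
If $h|_W \in 1 + I\fm_x\sO_{W,x}$ for every prime divisor $W \not\subset D$ through $x$
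with $\partial_W\xi \ne 0$, then $(\partial(\{h\} \cdot \xi))_x = 0$.
\end{enumerate}

Let $x \in \Sigma$. If $x$ satisfies (i), we apply ($*$) with $h = f'$. If
$x \in P_2$, we apply ($*$) with $h = g'$ and $\xi = \{f'\} \cdot \theta$, using
\eqref{eqn:n} and \eqref{eqn:g}. If $x$ satisfies (ii), then for every prime divisor
$W \not\subset D$ through $x$,
\[
\partial_W\gamma' = \pm\,\ord_W(g') \, \{f'|_W, u_1|_W, \ldots, u_{r-1}|_W\},
\]
and this restricts to an element of $M_r(T_x)$ by definition. In all three cases,
$(\partial\gamma')_x = 0$.

Finally, we have
\[
\gamma' - \gamma = \{f'/f, g\} \cdot \theta + \{f', g'/g\} \cdot \theta .
\]
At $y$, we apply ($*$) to the first term with $h = f'/f$, using \eqref{eqn:f}. We
apply it to the second term with $h = g'/g$, using \eqref{eqn:n} and \eqref{eqn:g}.
Hence $(\partial\gamma')_y = (\partial\gamma)_y$.
\qed

\section{Comparison with the idele class group}\label{sec:BF}
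In this section we prove the main results. Throughout, $V$ denotes an iterated
Henselization of $X$. Thus $V_{(r)}$ is the set of points of codimension $d - r$.

\subsection{The Cousin complex}
Put $\sF = \Ker(\wh{\sK}_{d,V} \to \iota_*\wh{\sK}_{d,D})$. The formation of this
sheaf commutes with Henselization. On $X$, the map $\sK^M_{d,(X,D)} \to \sF$ is an
isomorphism if $d = 1$. If $d \ge 2$, its kernel and cokernel are supported at closed
points by (K2), since all other points have infinite residue fields. They therefore
have no higher cohomology. In both cases $C_{KS}(X,D) = H^d(X, \sF)$, compatibly with
the classes of closed points of $U$.

Consider the coniveau spectral sequence
\[
E_1^{p,q} = \bigoplus_{x \in V_{(d-p)}} H^{p+q}_x(V_x, \sF)
\ \Rightarrow \ H^{p+q}(V, \sF).
\]
Its row $q = 0$ is the Cousin complex. We put $C_r(V) = E_1^{d-r,0}$ and write
$\Delta \colon C_r(V) \to C_{r-1}(V)$ for the differential.

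Applying (K3) to $V_x$ and $V_x \setminus \{x\}$ shows that $E_1^{p,q} = 0$ for
$q > 0$. Hence the edge map $H^p(V,\sF) \to E_2^{p,0}$ is bijective for $p = \dim V$
and surjective for $p = \dim V - 1$. For $X$, this gives
\begin{equation}\label{eqn:Global}
C_{KS}(X,D) = C_0(X)/\Delta C_1(X).
\end{equation}
For $y \in V_{(r-1)}$, the scheme $V_y$ has no higher cohomology. So $\Delta$ induces
isomorphisms
\begin{align}
C_d(V_y)/\sF(V_y) &\xrightarrow{\cong} H^1_y(V_y, \sF)
&& \text{if } r = d, \label{eqn:Local-1} \\
C_r(V_y)/\Delta C_{r+1}(V_y) &\xrightarrow{\cong} H^{d-r+1}_y(V_y, \sF)
&& \text{if } r < d. \label{eqn:Local-2}
\end{align}

By (K2), the Cousin complex of $V \setminus D$ is its Gersten complex. We can thus
write $C_r(V) = G_r(V) \oplus C^D_r(V)$, where $C^D_r(V)$ is the sum over the points of
$D$. The restriction of $\Delta$ to $G_r(V)$ is $\partial + \delta$ for a map
\[
\delta \colon G_r(V) \to C^D_{r-1}(V) =
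\bigoplus_{y \in V_{(r-1)} \cap D} H^{d-r+1}_y(V_y, \sF).
\]
The spectral sequence is functorial for $V_y \to V$, so the $y$-component of
$\delta(\alpha)$ is $\delta(\alpha|_{V_y})$.

\subsection{Vanishing of the boundary along $D$}
The deformation used in Lemma~\ref{lem:Norm} also proves the following.

\begin{prop}\label{prop:Vanish}
For $1 \le r \le d$, we have $\delta(M_r(V)) = 0$.
\end{prop}
\begin{proof}
We may assume that $V = \Spec R$ is Henselian local, with closed point
$y \in V_{(r-1)} \cap D$. Let $\fm$ be the maximal ideal of $R$, write $I = (s)$, and
put $i = d - r$. Let $w \in V_{(r)} \setminus D$, with closure $W = \{w,y\}$. Then
$B = B(w)$ is a discrete valuation ring, finite over $R$. Take a generator
$\alpha = \{1 + sa, u_2, \ldots, u_r\}$ of $M(w)$, with $a \in B$ and
$u_j \in B^\times$. In view of the exact localization sequence
\[
H^i_W(V, \sF) \to K_r(k(w)) \xrightarrow{\delta} H^{i+1}_y(V, \sF),
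\]
it suffices to lift $\alpha$ to $H^i_W(V, \sF)$.

Let $Y = \Spec R[z]_{(\fm, z)}$, with projection $\rho \colon Y \to V$, and let
$W' = \rho^{-1}(W)$. For $c \in \fm$, let $\sigma_c \colon V \to Y$ be the section
$z = c$. The normalization of $W'$ is the spectrum of the local ring
$B[z]_{(\fr,z)}$, where $\fr$ is the maximal ideal of $B$. The elements $1 + za$ and
$u_j$ are units of this ring. So \eqref{eqn:Purity} gives a class
\[
\xi = \{1 + za, u_2, \ldots, u_r\} \in H^i_{W'}(Y, \wh{\sK}_d).
\]
We claim that
\begin{equation}\label{eqn:Special}
\sigma_c^*(\xi) = \{1 + ca, u_2, \ldots, u_r\}
\quad \text{in } H^i_W(V, \wh{\sK}_d) \subset K_r(k(w)).
\end{equation}
To check this, we may localize $V$ at $w$ and $Y$ at $\sigma_c(w)$. Then $W'$ becomes
$\Spec k(w)[z]_{(z-c)}$. The entries of $\xi$ are units on this scheme, so they lift
to units on $Y$. Let $\tau$ be the symbol of these lifts, and let $[w]$ be the
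generator of $H^i_w(V, \wh{\sK}_i) = \Z$. We have $\xi = \rho^*[w] \cdot \tau$. Hence
$\sigma_c^*(\xi) = [w] \cdot \sigma_c^*(\tau)$, which proves the claim.

On the original $Y$, define $\sG$ by the sequence
\[
0 \to \sG \to \wh{\sK}_{d,Y} \to (\sigma_0)_*\wh{\sK}_{d,V} \to 0,
\]
which is exact by (K2). By \eqref{eqn:Special}, we have $\sigma_0^*(\xi) = 0$. So
$\xi$ lifts to a class $\xi' \in H^i_{W'}(Y, \sG)$. The sections $\sigma_s$ and
$\sigma_0$ agree on $D$, so pull-back by $\sigma_s$ carries $\sG$ into $\sF$. By
\eqref{eqn:Special} again, $\sigma_s^*(\xi') \in H^i_W(V, \sF)$ lifts $\alpha$.
\end{proof}

\subsection{Proofs of the main results}
We can now run the induction.

\begin{prop}\label{prop:Induction}
For every iterated Henselization $V$ of $X$ and every $1 \le r \le d$, the following
hold.
\begin{enumerate}
\item[$(a_r)$]
The map $\delta \colon G_r(V) \to C^D_{r-1}(V)$ is surjective.
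\item[$(b_r)$]
The inclusion $G_{r-1}(V) \subset C_{r-1}(V)$ induces an isomorphism
\[
G_{r-1}(V)/\partial M_r(V) \xrightarrow{\cong} C_{r-1}(V)/\Delta C_r(V).
\]
\end{enumerate}
\end{prop}
\begin{proof}
We use descending induction on $r$, for all $V$ at once. By
Lemma~\ref{lem:Local}(1) and Proposition~\ref{prop:Vanish}, the map $\delta$ factors as
\begin{equation}\label{eqn:Factor}
G_r(V) \twoheadrightarrow G_r(V)/M_r(V) \cong \bigoplus_y Q_y
\xrightarrow{\oplus \delta_y} \bigoplus_y H^{d-r+1}_y(V_y, \sF),
\end{equation}
where $y$ runs through $V_{(r-1)} \cap D$.

If $r = d$, then $\sF(V_y) = M_d(V_y)$ by \eqref{eqn:Kernel}, and $\delta_y$ is
bijective by \eqref{eqn:Local-1}. If $r < d$, we combine \eqref{eqn:Local-2} with
$(b_{r+1})$ for $V_y$. This shows that $\delta_y$ is surjective and that its kernel is
the image of $\partial M_{r+1}(V_y)$. In both cases $(a_r)$ follows. Moreover, by
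Proposition~\ref{prop:Key}, the kernel of $\oplus\delta_y$ in \eqref{eqn:Factor} lies
in the image of $\partial G_{r+1}(V)$. Thus
\[
M_r(V) \subset \Ker(\delta) \subset M_r(V) + \partial G_{r+1}(V).
\]
Since $\partial^2 = 0$, we obtain
\begin{equation}\label{eqn:Intersect}
G_{r-1}(V) \cap \Delta G_r(V) = \partial(\Ker(\delta)) = \partial M_r(V).
\end{equation}

Next, we have $C_r(V) = G_r(V) + \Delta G_{r+1}(V)$. This follows from $(a_{r+1})$ if
$r < d$, and from $C^D_d(V) = 0$ if $r = d$. Hence $\Delta C_r(V) = \Delta G_r(V)$.
So the map in $(b_r)$ is well defined and injective by \eqref{eqn:Intersect}. It is
surjective by $(a_r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Take $V = X$ in $(b_1)$. The source is $\CH_0(X|D)$ by \eqref{eqn:Chow}, and the target
is $C_{KS}(X,D)$ by \eqref{eqn:Global}. The map sends a closed point $x \in U$ to the
image of $1 \in \Z = H^d_x(X, \sF)$, so it is the cycle class map.
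\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PF}]
By Theorem~\ref{thm:Main}, we may work with Chow groups with modulus. These are
covariant for proper morphisms $f$ with $f^*(D) \subset D'$
\cite[Lemma~2.7]{Binda-Saito}. Suppose that $D' = f^*(D)$ and that $f$ is an
isomorphism over $U$. Since $f$ is proper, the closures in $X'$ and in $X$ of an
integral curve in $U$ have the same normalization. So $\CH_0(X'|D')$ and $\CH_0(X|D)$
have the same generators and relations.
\end{proof}

\end{document}
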